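# A deterministic global flow for the lowest Landau level equation at white noise regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Germain, Hani and Thomann constructed weak solutions of the continuous resonant equation on the Bargmann–Fock space for almost every white noise datum, without uniqueness. We prove that global solutions exist for *every* datum in $\mathcal H^{-3/2}$, half a derivative below white noise, and that norm inflation occurs below this exponent. On an explicit invariant space of full white noise measure, solutions are unconditionally unique and stable under arbitrary approximation of the data. They form a flow that preserves white noise. We also obtain global well-posedness in $\mathcal H^{-1/2}$ and in $L^\infty$. The main tool is a maximum principle for the twice-integrated mass distribution.

## 1. Introduction

### 1.1. Setting

Write $\langle z\rangle=1+|z|$ and $\varphi_k(z)=(\pi k!)^{-1/2}z^ke^{-|z|^2/2}$. Let $\mathcal F$ be the space of polynomially bounded functions $u=f(z)e^{-|z|^2/2}$ with $f$ entire. Equivalently, $u=\sum_{k\ge0}c_k\varphi_k$ with $(c_k)$ polynomially bounded [4, §2.3]. The harmonic Sobolev spaces $\mathcal H^{-\sigma}\subset\mathcal F$ and the space $X^{-1}$ are defined by
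$$\|u\|_{-\sigma}^2=\sum_{k\ge0}(k+1)^{-\sigma}|c_k|^2,\qquad X^{-1}=\bigcap_{\sigma>1}\mathcal H^{-\sigma}.$$
White noise $\mu$ is the law of $\sum g_k\varphi_k$, where the $g_k$ are independent standard complex Gaussians. It is carried by $X^{-1}$.

On $\mathcal F$, up to a constant rescaling of time, the continuous resonant equation is the lowest Landau level equation
$$i\partial_tu=\Pi(|u|^2u),\qquad \Pi g(z)=\frac1\pi\int_{\mathbb C}e^{z\bar\zeta-|z|^2/2-|\zeta|^2/2}g(\zeta)\,d\zeta .\tag{1}$$
Here $d\zeta$ is Lebesgue measure, and the kernel has modulus $\pi^{-1}e^{-|z-\zeta|^2/2}$. With $b_S(k)=2^{-S}\binom Sk$, the equation reads [4, §2.2]
$$i\dot c_k=N_k(u):=\frac1{2\pi}\sum_{S\ge k}\sqrt{b_S(k)}\;\overline{c_{S-k}}\,Q_S,\qquad Q_S=\sum_{j=0}^S\sqrt{b_S(j)}\,c_jc_{S-j}.\tag{2}$$
Since $b_S(k)\le (S+1)^k2^{-S}$, the series converges absolutely for every $u\in\mathcal F$.

For $a\in\mathbb C$ and $R\ge1$, put
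$$\Lambda_{a,R}(u)=\sup_{r\ge R}\ r^{-3}\int_{B(a,r)}|u|^2 .$$

**Definition.** A *solution* on an interval $I\ni0$ is a map $u:I\to\mathcal F$ whose coefficients are $C^1$ and satisfy (2), and for which $\Lambda_{0,1}(u(t))$ is locally bounded. A *Galerkin solution of order $n$* satisfies (2) for $k\le n$ and has $c_k=0$ for $k>n$.

By Lemma 1 below, every distributional solution of (2) in $L^\infty_{\rm loc}(I;\mathcal H^{-3/2})$ is a solution in this sense. Galerkin solutions conserve $\sum|c_k|^2$, so they are global.

### 1.2. Previous results

Germain, Hani and Thomann [5, Theorem 2.6] proved that for $\mu$-almost every datum there is a solution in $\bigcap_{\sigma>1}C(\mathbb R;\mathcal H^{-\sigma})$, with law $\mu$ at each time. Their compactness argument gives neither uniqueness nor a flow, and they state that they cannot define a flow at this regularity. They obtain an almost sure flow for Gibbs measures, which are one derivative smoother [5, Theorem 2.5].

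On the deterministic side, Nier [8] proved global well-posedness in $L^2\cap\mathcal F$. Gérard, Germain and Thomann [4, §3] proved local well-posedness in $L^p\cap\mathcal F$ for $1\le p\le\infty$, and global well-posedness for $2\le p\le4$. Later work treats the growth of positive Sobolev norms [9] and periodic solutions [6]. To my knowledge, these are the best available results. None of the deterministic ones covers white noise, which is almost surely unbounded.

### 1.3. New results

**Theorem A (existence and its threshold).**

1. If $u_0\in\mathcal F$ and $\int_{B(0,r)}|u_0|^2=o(r^3)$, there is a global solution with datum $u_0$. This applies to every $u_0\in\mathcal H^{-3/2}$.
2. Let $0<\sigma\le3/2$. Every global solution with $u_0\in\mathcal H^{-\sigma}$ belongs to $C(\mathbb R;\mathcal H^{-\sigma})$. If $\sigma<3/2$, then
$$\|u(t)\|_{-\sigma}\le C_\sigma\|u_0\|_{-\sigma}\big(1+|t|\,\|u_0\|_{-\sigma}^2\big)^{\sigma/(3-2\sigma)}.$$
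3. If $\sigma>3/2$, there are global solutions $v_n\in C(\mathbb R;\mathcal H^{-\sigma})$ and times $t_n\to0$ with $\|v_n(0)\|_{-\sigma}\to0$ and $\|v_n(t_n)\|_{-\sigma}\to\infty$.

Let $Y\subset\mathcal F$ be the space defined by the norm
$$\|u\|_Y^2=\sup_{a\in\mathbb C}\ \sup_{r\ge\langle a\rangle^{1/3}}\ \frac1{r^2(\langle a\rangle+r)^{1/3}}\int_{B(a,r)}|u|^2 .$$
It contains every $u\in\mathcal F$ with $|u(z)|\le C\langle z\rangle^{1/6}$. We check in Section 2 that $\mathcal H^{-1/2}\subset Y\subset\mathcal H^{-\sigma}$ for $\sigma>7/6$.

**Theorem B (uniqueness and stability).**

1. For every $u_0\in Y$ there is exactly one global solution $\Phi_tu_0$, and every solution on an interval with this datum coincides with it. The maps $\Phi_t$ form a one-parameter group on $Y$, and
$$\|\Phi_tu_0\|_Y\le C\|u_0\|_Y\big(1+|t|\,\|u_0\|_Y^2\big)^{7/4}.$$
2. Let $0<\sigma\le3/2$ and $u_0\in Y\cap\mathcal H^{-\sigma}$. Let $v_n$ be global solutions, or Galerkin solutions of orders tending to infinity, with $v_n(0)\to u_0$ in $\mathcal H^{-\sigma}$. Then $v_n(t)\to\Phi_tu_0$ in $\mathcal H^{-\sigma}$, locally uniformly in $t$. In particular, (1) is globally well-posed in $\mathcal H^{-\sigma}$ for $0<\sigma\le1/2$.
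3. For bounded data,
$$\|\Phi_tu_0\|_{L^\infty}\le C\|u_0\|_{L^\infty}\big(1+|t|\,\|u_0\|_{L^\infty}^2\big).$$
Equation (1) is globally well-posed in $L^p\cap\mathcal F$ for all $1\le p\le\infty$.

**Theorem C (white noise).** The linear space $\Sigma=Y\cap X^{-1}$ has full $\mu$-measure. For every $u_0\in\Sigma$, equation (1) has a unique solution in $\bigcap_{\sigma>1}C(\mathbb R;\mathcal H^{-\sigma})$. The flow $\Phi_t$ maps $\Sigma$ onto itself and preserves $\mu$. For $\mu$-almost every $u_0$,
$$|\Phi_tu_0(z)|\le C(u_0)\sqrt{\log(2+|t|+|z|)}\qquad\text{for all }t\in\mathbb R,\ z\in\mathbb C.\tag{3}$$
The weak solutions of [5] are almost surely trajectories of $\Phi$.

Thus uniqueness holds in the whole class in which [5] proves existence. We do not settle uniqueness for data outside $Y$, and we do not treat the non-holomorphic problems of [5, Remark 2.7].

### 1.4. Method

We study the convex function
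$$W(x)=\sum_k(x-k)_+|c_k|^2 .$$
The interactions in (2) conserve both $\sum|c_k|^2$ and $\sum k|c_k|^2$. This yields a nonlocal version of the inequality $|\partial_tW|\lesssim (1+x)^{3/2}(\partial_x^2W)^2$. So $W$ is a subsolution of a degenerate parabolic equation and can be controlled by barriers, although (1) is Hamiltonian.

Several ingredients have classical antecedents. The quantities $\Lambda_{a,R}$ are modelled on the norms of Bénilan, Crandall and Pierre [1] for the porous medium equation. Symmetrization against convex test functions is familiar from kinetic equations [3]. The last step of the uniqueness proof is an Ovsyannikov-type argument, in the spirit of the theory of infinite lattice systems [7]. Deducing logarithmic bounds from invariance follows Bourgain [2].

## 2. Preliminaries

The numbers $\pi|\varphi_k(z)|^2$ form a Poisson distribution of mean $|z|^2$. Cauchy–Schwarz therefore gives
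$$\sum_k|c_k||\varphi_k(z)|\le C_\sigma\|u\|_{-\sigma}\langle z\rangle^\sigma\qquad(\sigma\ge0).$$
By dominated convergence from finite sums, $N_k(u)$ is the $k$-th coefficient of $\Pi(|u|^2u)$ for every $u\in\mathcal F$. By Fubini's theorem, for paths locally bounded in some $\mathcal H^{-\sigma}$, equation (2) is equivalent to the time-integrated form of (1) at every point $z$.

The magnetic translations
$$\tau_au(z)=e^{(\bar za-z\bar a)/2}u(z+a)$$
preserve $\mathcal F$, commute with $\Pi$, and satisfy $|\tau_au(z)|=|u(z+a)|$. Hence they map solutions to solutions. The sub-mean value inequality for the entire function $e^{|z|^2/2}\tau_au$ gives
$$|u(a)|^2\le\frac e\pi\int_{B(a,1)}|u|^2.\tag{4}$$

Let $m(x)=\sum_{k\le x}|c_k|^2$. We regard $W$ as a function on $\mathbb R$, vanishing for $x\le0$. For $L\ge1$ and $p\in\{5/2,3\}$, set
$$[u]_{p,L}=\sup_{x\ge0}\frac{W(x)}{(x+L)^p},\qquad \|u\|_{\sigma,L}^2=\sum_k(k+L)^{-\sigma}|c_k|^2 .$$

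**Lemma 1.** For $r,R,L\ge1$ and $0<\sigma<2$,
$$m(r^2)\le2\int_{B(0,2r)}|u|^2,\qquad \int_{B(0,r)}|u|^2\le m(3r^2)+\sum_{k>3r^2}e^{-k/3}|c_k|^2,\tag{5}$$
$$\Lambda_{0,R}(u)\asymp\sup_{x\ge R^2}x^{-3/2}m(x)\asymp[u]_{5/2,R^2},\tag{6}$$
$$[u]_{p,L}\le\|u\|_{p-1,L}^2,\qquad \|u\|_{\sigma,L}^2\asymp_\sigma\sum_{j\ge0}(2^jL)^{2-\sigma}[u]_{3,2^jL}.\tag{7}$$
The implied constants do not depend on $R$ or $L$.

*Proof.* By angular orthogonality,
$$\int_{B(0,r)}|u|^2=\sum_k|c_k|^2\,\mathbb P(\Gamma_k\le r^2),$$
where $\Gamma_k$ has density $s^ke^{-s}/k!$ on $(0,\infty)$ and mean $k+1$. If $k\le r^2$, Markov's inequality gives $\mathbb P(\Gamma_k\le4r^2)\ge1/2$. If $k>3r^2$, then
$$\mathbb P(\Gamma_k\le r^2)\le e^{r^2}\mathbb Ee^{-\Gamma_k}=e^{r^2}2^{-k-1}\le e^{-k/3}.$$
This proves (5). Since $|c_k|^2\le m(k)$, it also proves the first equivalence in (6). The second follows from $W(x)\le(x+L)\,m(x+L)$ and $x\,m(x)\le W(2x)$, with $L=R^2$.

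The first part of (7) follows from $(x-k)_+(x+L)^{-p}\le(k+L)^{1-p}$. With $L_j=2^jL$ we thus have
$$\tfrac1{27}L_j^{-2}m(L_j)\le[u]_{3,L_j}\le\sum_k(k+L_j)^{-2}|c_k|^2 .$$
Multiply by $L_j^{2-\sigma}$ and sum in $j$. The second part of (7) follows from
$$\sum_{j:\,L_j\ge k}L_j^{-\sigma}\gtrsim(k+L)^{-\sigma},\qquad\sum_jL_j^{2-\sigma}(k+L_j)^{-2}\lesssim_\sigma(k+L)^{-\sigma}.\qquad\square$$

We can now check the inclusions for $Y$. If $u\in Y$, then (5) gives $m(x)\lesssim\|u\|_Y^2x^{7/6}$ for $x\ge1$, so $u\in\mathcal H^{-\sigma}$ for $\sigma>7/6$. If $u\in\mathcal H^{-1/2}$, then (5) gives $\int_{B(a,r)}|u|^2\lesssim(\langle a\rangle+r)\|u\|_{-1/2}^2$. Since $\langle a\rangle+r\le2r^3$ for $r\ge\langle a\rangle^{1/3}$, we get $u\in Y$.

## 3. The maximum principle

For both solutions and Galerkin solutions,
$$\partial_tW(t,x)=J(x):=2\operatorname{Im}\sum_k(x-k)_+\,\overline{c_k}\,N_k(u).$$

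**Lemma 2 (flux bound).** Let $x\ge0$, $\ell=\sqrt{x+1}$, and $w_k=(1+|k-x|/\ell)^{-3}$. For every $u\in\mathcal F$,
$$|J(x)|\le C\ell\Big(\sum_kw_k|c_k|^2\Big)^2 ,$$
with an absolute constant $C$.

*Proof.* Put $\chi(k)=(x-k)_+$. Insert (2) and symmetrize under $k\leftrightarrow S-k$. This gives
$$J(x)=\frac1{2\pi}\operatorname{Im}\sum_{S\ge0}Q_S\sum_{k=0}^S\big[\chi(k)+\chi(S-k)-2\chi(S/2)\big]\sqrt{b_S(k)}\;\overline{c_kc_{S-k}} .$$
We were free to subtract $2\chi(S/2)$ because its contribution, $2\chi(S/2)|Q_S|^2$, is real. All sums converge absolutely, since $\chi$ vanishes on $[x,\infty)$.

Fix $S$, and put $\xi=|k-S/2|/\ell$ and $\theta=|x-S/2|/\ell$. The identity
$$(y+h)_++(y-h)_+-2y_+=(h-|y|)_+\qquad(h\ge0)\tag{8}$$
shows that the bracket equals $\ell(\xi-\theta)_+$. Also,
$$(w_kw_{S-k})^{-1}\le(1+\theta+\xi)^6.$$
Let $\mathbb E$ denote expectation in $k$ under the binomial law $b_S$. Apply Cauchy–Schwarz with weights $w_kw_{S-k}$ to $Q_S$ and to the inner sum. We obtain
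$$|J(x)|\le\frac\ell{2\pi}\sum_S(A_SB_S)^{1/2}\sum_{k=0}^Sw_kw_{S-k}|c_k|^2|c_{S-k}|^2,$$
where
$$A_S=\mathbb E(1+\theta+\xi)^6,\qquad B_S=\mathbb E\big[(\xi-\theta)_+^2(1+\theta+\xi)^6\big].$$
It suffices to bound $A_SB_S$ uniformly in $S$ and $x$.

Let $\Theta=\max(1,\theta)$. Then $S\le2x+2\theta\ell\le4\Theta\ell^2$. The binomial moment bound $\mathbb E|k-S/2|^q\le C_qS^{q/2}$ gives $\mathbb E\xi^q\le C_q\Theta^{q/2}$. Hence $A_S\le C\Theta^6$, and $B_S\le C$ when $\theta\le1$. When $\theta>1$,
$$B_S\le3^6\,\mathbb E\big[\xi^8\mathbf 1_{\xi>\theta}\big]\le3^6\theta^{-20}\,\mathbb E\xi^{28}\le C\theta^{-6}.$$
In both cases $A_SB_S\le C$. $\square$

Mass cannot concentrate near a point where a smooth barrier touches $W$ from above. The next lemma uses this to bound the flux there.

**Lemma 3 (flux at a contact point).** There is an absolute constant $C_0$ with the following property. Let $L\ge1$, $\alpha,\beta\ge0$, and
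$$\Psi(y)=\alpha(y+L)_+^{5/2}+\beta(y+L)_+^3 .$$
If $W\le\Psi$ on $[0,\infty)$ and $W(x)=\Psi(x)$ at some $x\ge0$, then
$$|J(x)|\le C_0(x+L)^{-5/2}W(x)^2 .$$

*Proof.* Put $X=x+L$. Since $W$ vanishes on $(-\infty,0]$, we have $W\le\Psi$ on all of $\mathbb R$. The function $\Psi$ is $C^2$, its second derivative is nondecreasing, and
$$\Psi''(x+s)\le6(1+s/X)X^{-2}\Psi(x)\qquad(s\ge0).$$
By (8) and the contact condition, for every $h>0$,
$$\begin{aligned}h\sum_{|k-x|\le h}|c_k|^2&\le W(x+2h)+W(x-2h)-2W(x)\\&\le\Psi(x+2h)+\Psi(x-2h)-2\Psi(x)\\&\le24h^2(1+2h/X)X^{-2}W(x).\end{aligned}$$
Take $h=2^j\ell$ with $j\ge0$. As $\ell\le X$, we get
$$\sum_{|k-x|\le2^j\ell}|c_k|^2\le72\cdot4^j\,\ell X^{-2}W(x).$$
We have $w_k\le8^{1-j}$ when $|k-x|>2^{j-1}\ell$. Summing over $j$ gives
$$\sum_kw_k|c_k|^2\le C\ell X^{-2}W(x).$$
Lemma 2 now yields $|J(x)|\le C\ell^3X^{-4}W(x)^2$. Since $\ell\le X^{1/2}$, the lemma follows. $\square$

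**Proposition 4.** Let $u$ be a solution or a Galerkin solution on $I$, with datum $u_0$. If $L\ge1$, $t\in I$ and $2C_0|t|\,[u_0]_{5/2,L}\le1$, then
$$[u(t)]_{5/2,L}\le2[u_0]_{5/2,L},\qquad[u(t)]_{3,L}\le e\,[u_0]_{3,L}.$$

*Proof.* Lemma 3 bounds $|\partial_tW|$, so both time directions are treated in the same way. We work on $[0,T]\subset I$, where $2C_0T[u_0]_{5/2,L}\le1$. By (6) and the definition of a solution,
$$B:=\sup_{0\le t\le T}[u(t)]_{5/2,L}<\infty .$$

Choose $\lambda_0>[u_0]_{5/2,L}$ with $C_0\lambda_0T<1$. Put $\lambda(t)=\lambda_0/(1-C_0\lambda_0t)$, so that $\dot\lambda=C_0\lambda^2$. Fix $K>2C_0B$ and $\varepsilon>0$. With $X=x+L$, define
$$\Psi(t,x)=\lambda(t)X^{5/2}+E(t,x),\qquad E(t,x)=\varepsilon e^{Kt}X^3 .$$
We have $W<\Psi$ at $t=0$. Since $W\le BX^{5/2}$, we also have $W<\Psi$ for large $x$, uniformly in $t\in[0,T]$.

Suppose that $W<\Psi$ fails somewhere. By compactness, there are a first time $t>0$ and a point $x\ge0$ with
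$$W(t,\cdot)\le\Psi(t,\cdot),\qquad W(t,x)=\Psi(t,x),\qquad\partial_tW(t,x)\ge\partial_t\Psi(t,x).$$
At this point $W^2\le\lambda^2X^5+2EW$. Lemma 3 therefore gives
$$\partial_tW\le C_0\lambda^2X^{5/2}+2C_0BE<\dot\lambda X^{5/2}+KE=\partial_t\Psi,$$
a contradiction. Letting $\varepsilon\to0$ and then $\lambda_0\downarrow[u_0]_{5/2,L}$, we obtain $B\le2[u_0]_{5/2,L}$. This is the first bound, and it implies $C_0BT\le1$.

For the second bound, use the barrier $\Psi=\beta e^{Kt}X^3$, now with $\beta>[u_0]_{3,L}$ and $K>C_0B$. Again $W<\Psi$ at $t=0$ and for large $x$. At a first contact point, Lemma 3 would give
$$\partial_tW\le C_0BW<K\Psi=\partial_t\Psi,$$
which is impossible. Let $\beta\downarrow[u_0]_{3,L}$ and $K\downarrow C_0B$. $\square$

We record two consequences.

First, apply Proposition 4 to $\tau_au$ and use (6). There are absolute constants $c_1,C_1>0$ such that every solution satisfies, for all $a\in\mathbb C$ and $R\ge1$,
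$$|t|\,\Lambda_{a,R}(u_0)\le c_1\quad\Longrightarrow\quad\Lambda_{a,R}(u(t))\le C_1\Lambda_{a,R}(u_0).\tag{9}$$

Second, $[u_0]_{5/2,L}$ is nonincreasing in $L$. So if the hypothesis of Proposition 4 holds for $L$, it holds for every $2^jL$. By (7), solutions and Galerkin solutions satisfy, for $0<\sigma\le3/2$,
$$2C_0|t|\,\|u_0\|_{3/2,L}^2\le1\quad\Longrightarrow\quad\|u(t)\|_{\sigma,L}\le C_\sigma\|u_0\|_{\sigma,L}.\tag{10}$$

## 4. Proof of Theorem A

**Lemma 5.** Let $v_n$ be solutions on $[-T,T]$, or Galerkin solutions of orders tending to infinity. Suppose that $\sup_{n}\sup_{|t|\le T}[v_n(t)]_{5/2,L}<\infty$ for some $L$. Then a subsequence converges to a solution on $[-T,T]$, each coefficient converging uniformly in time.

*Proof.* By (6), the coefficients are bounded by $C(k+1)^{3/4}$, uniformly in $n$ and $t$. For each $k$, the series defining $N_k(v_n(t))$ therefore has a summable majorant independent of $n$ and $t$. In particular, each coefficient is Lipschitz in time, uniformly in $n$.

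Arzelà–Ascoli and a diagonal argument give a convergent subsequence. Dominated convergence lets us pass to the limit in the integrated form of (2). The bound on $[\,\cdot\,]_{5/2,L}$ persists because $W(x)$ involves only finitely many coefficients. $\square$

**Part 1.** By (6), the hypothesis says that $[u_0]_{5/2,L}\to0$ as $L\to\infty$. By (7) and dominated convergence, this holds for every $u_0\in\mathcal H^{-3/2}$.

Let $v_n$ be the Galerkin solution of order $n$ with datum $P_nu_0=\sum_{k\le n}c_k\varphi_k$. Given $T$, choose $L$ with $2C_0T[u_0]_{5/2,L}\le1$. Since $[P_nu_0]_{5/2,L}\le[u_0]_{5/2,L}$, Proposition 4 supplies the hypothesis of Lemma 5. A diagonal argument over $T\in\mathbb N$ gives a global solution.

**Part 2.** We have $\|u_0\|_{3/2,L}\le\|u_0\|_{\sigma,L}\to0$ as $L\to\infty$. For fixed $T$ and large $L$, (10) gives
$$\sup_{|t|\le T}\sum_{k\ge L}(k+1)^{-\sigma}|c_k(t)|^2\le2^\sigma\sup_{|t|\le T}\|u(t)\|_{\sigma,L}^2\le C_\sigma\|u_0\|_{\sigma,L}^2.\tag{11}$$
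The tails are uniformly small and each coefficient is continuous. Hence $u\in C(\mathbb R;\mathcal H^{-\sigma})$.

For $\sigma<3/2$, we have
$$\|u_0\|_{3/2,L}^2\le L^{\sigma-3/2}\|u_0\|_{-\sigma}^2,\qquad \|u\|_{\sigma,L}\le\|u\|_{-\sigma}\le L^{\sigma/2}\|u\|_{\sigma,L}.$$
The growth bound follows from (10) with $L=(1+2C_0|t|\,\|u_0\|_{-\sigma}^2)^{2/(3-2\sigma)}$.

**Part 3.** We construct an explicit solution of infinite mass, concentrated on a rotating line. It is a variant of the bounded stationary wave $e^{(z^2-|z|^2)/2}$ of [4, 6]. Let
$$f(z)=ze^{z^2/2},\qquad U=fe^{-|z|^2/2}.$$
Then $|U(z)|=|z|e^{-(\operatorname{Im}z)^2}$, so $\int_{B(0,r)}|U|^2\le Cr^3$.

Completing the square gives, for $p,q\in\mathbb C$,
$$G(p,q):=\frac1\pi\int_{\mathbb C}e^{-2|\zeta|^2+\zeta^2+\bar\zeta^2/2+p\zeta+q\bar\zeta}\,d\zeta=\frac1{\sqrt2}\,e^{p^2/4+pq+q^2/2}.$$
Therefore
$$e^{|z|^2/2}\,\Pi(|U|^2U)(z)=\partial_p^2\partial_qG(0,z)=\frac{z^3+\frac52z}{\sqrt2}\,e^{z^2/2}=\frac{zf'(z)+\frac32f(z)}{\sqrt2}.$$
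The projection $\Pi$ commutes with rotations. It follows that, for $A>0$ and $\omega=A^2/\sqrt2$,
$$u_A(t,z)=Ae^{-3i\omega t/2}\,U(e^{-i\omega t}z)$$
is a global solution.

For $d\ge2$, let $v=\tau_{id}u_A$. By (6), the tails of any solution are locally uniformly small in $\mathcal H^{-\sigma}$ for $\sigma>3/2$, so $v\in C(\mathbb R;\mathcal H^{-\sigma})$. The mass of $v(0)$ in $B(0,r)$ is at most $CA^2d^4e^{-d^2/2}$ for $r\le d/2$, and at most $CA^2r^3$ for $r\ge d/2$. By (5),
$$\|v(0)\|_{-\sigma}^2\le C_\sigma\sum_{j\ge0}4^{-j\sigma}\int_{B(0,2^{j+1})}|v(0)|^2\le C_\sigma A^2d^{3-2\sigma}.$$
At time $t_*=\pi/(2\omega)$ the line passes through the origin, and
$$\|v(t_*)\|_{-\sigma}\ge|c_0(t_*)|=\sqrt\pi\,|v(t_*,0)|=\sqrt\pi A\,|U(d)|=\sqrt\pi Ad .$$
Take $d=n$ and $A=\log n$. $\square$

## 5. Proof of Theorem B

**Part 1.** A global solution exists because $Y\subset\mathcal H^{-3/2}$. We first show that *every* solution $u$ with $u_0\in Y$ remains in $Y$.

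Put $A=\|u_0\|_Y$ and $K=(1+2|t|A^2/c_1)^{3/2}$. For $R\ge K\langle a\rangle^{1/3}$,
$$\Lambda_{a,R}(u_0)\le A^2\big(\langle a\rangle R^{-3}+R^{-2}\big)^{1/3}\le2A^2K^{-2/3}.$$
Thus (9) applies and gives
$$\int_{B(a,R)}|u(t)|^2\le C_1A^2R^2(\langle a\rangle+R)^{1/3}.$$
Taking $R=Kr$ with $r\ge\langle a\rangle^{1/3}$ yields $\|u(t)\|_Y^2\le C_1K^{7/3}A^2$. This is the stated bound.

Now let $u$ and $v$ be two solutions on $[0,T]$ with the same datum in $Y$. By (4), $|u(t,z)|^2\le C\|u(t)\|_Y^2\langle z\rangle$, and likewise for $v$. So there is $D>0$ with
$$|u(t,z)|^2,\ |v(t,z)|^2\le D\langle z\rangle\qquad(0\le t\le T).$$
The difference $g=u-v$ then satisfies
$$|g(t,z)|\le\frac{3D}\pi\int_0^t\!\!\int_{\mathbb C}e^{-|z-\zeta|^2/2}\langle\zeta\rangle\,|g(s,\zeta)|\,d\zeta\,ds .$$
For $\kappa>0$, let $T_\kappa=\min(T,1/\kappa)$ and
$$M=\sup_{0\le t\le T_\kappa}\ \sup_z\ e^{-(1+\kappa t)\langle z\rangle}|g(t,z)|<\infty .$$
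For $0\le\gamma\le2$ we have $\langle\zeta\rangle e^{\gamma\langle\zeta\rangle}\le\langle z\rangle e^{\gamma\langle z\rangle}e^{3|z-\zeta|}$. Hence, for $t\le T_\kappa$,
$$|g(t,z)|\le C_2DM\int_0^t\langle z\rangle e^{(1+\kappa s)\langle z\rangle}ds\le\frac{C_2D}\kappa\,M\,e^{(1+\kappa t)\langle z\rangle},$$
with $C_2$ absolute. The choice $\kappa=2C_2D$ gives $M\le M/2$, so $M=0$. Finitely many repetitions cover $[0,T]$. Negative times are treated in the same way.

The group property follows from uniqueness and the invariance of $Y$.

**Part 2.** Fix $T$. The data $v_n(0)$ form a relatively compact subset of $\mathcal H^{-\sigma}$, so
$$\sup_n\|v_n(0)\|_{\sigma,L}\to0\qquad(L\to\infty).$$
By (7), Proposition 4 and Lemma 5, every subsequence has a further subsequence that converges coefficientwise, uniformly on $[-T,T]$, to a solution with datum $u_0$. By Part 1, the limit is $\Phi_tu_0$. The tail bound (11) holds uniformly in $n$. Hence the whole sequence converges in $C([-T,T];\mathcal H^{-\sigma})$.

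For $\sigma\le1/2$ we have $\mathcal H^{-\sigma}\subset Y$, which gives global well-posedness.

**Part 3.** Let $A=\|u_0\|_{L^\infty}$. Then $\Lambda_{a,R}(u_0)\le\pi A^2/R$ for every $a$. Take $R=1+\pi|t|A^2/c_1$. By (4) and (9),
$$|\Phi_tu_0(a)|^2\le CR^3\Lambda_{a,R}(\Phi_tu_0)\le CA^2R^2 .$$
This is the stated bound.

By [4, §3.1], $L^p\cap\mathcal F$ embeds in $L^\infty$, and (1) is an ordinary differential equation in $L^p\cap\mathcal F$ whose vector field is Lipschitz on bounded sets. Its local solution equals $\Phi_tu_0$ by Part 1. Young's inequality gives
$$\|\Pi(|u|^2u)\|_{L^p}\le2\|u\|_{L^\infty}^2\|u\|_{L^p}.$$
Gronwall's lemma and the $L^\infty$ bound exclude blow-up. $\square$

## 6. Proof of Theorem C

**Full measure.** The norm $\|\cdot\|_Y$ is lower semicontinuous on $\mathcal H^{-3/2}$, so $\Sigma$ is a Borel set. For $\sigma>1$ we have $\mathbb E_\mu\|u\|_{-\sigma}^2<\infty$, so $\mu(X^{-1})=1$.

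Under $\mu$, each $u(z)$ is a centred complex Gaussian of variance $1/\pi$. Put $M_a(u)=\sup_{B(a,1)}|u|$. By (4), $M_a^2\le C\int_{B(a,2)}|u|^2$. Jensen's inequality then gives absolute constants $c,C>0$ with
$$\mathbb E_\mu\,e^{cM_a^2}\le C\qquad(a\in\mathbb C).\tag{12}$$
Borel–Cantelli over $a\in\mathbb Z+i\mathbb Z$ gives $|u(z)|\le C(u)\sqrt{\log(2+|z|)}$ almost surely. Hence $\mu(\Sigma)=1$.

Existence, uniqueness and $\Phi_t\Sigma=\Sigma$ follow from Theorem A(2) and Theorem B(1).

**Invariance.** The Galerkin flow $\Phi^n_t$ on $\mathbb C^{n+1}$ is Hamiltonian and conserves $\sum_{k\le n}|c_k|^2$. By Liouville's theorem, $\Phi_t^nP_nu_0$ and $P_nu_0$ have the same law under $\mu$.

By Theorem B(2), $\Phi_t^nP_nu_0\to\Phi_tu_0$ in $\mathcal H^{-3/2}$ for every $u_0\in\Sigma$. In particular, $(t,u_0)\mapsto\Phi_tu_0$ is Borel. For bounded continuous $F$ on $\mathcal H^{-3/2}$, dominated convergence gives
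$$\int F(\Phi_tu_0)\,d\mu=\lim_n\int F(\Phi^n_tP_nu_0)\,d\mu=\lim_n\int F(P_nu_0)\,d\mu=\int F\,d\mu .$$

**The bound (3).** Let $u(t)=\Phi_tu_0$. By (1),
$$V_a(t):=\sup_{B(a,1)}|\partial_tu(t)|\le C\int e^{-|\zeta-a|^2/4}|u(t,\zeta)|^3\,d\zeta .$$
Invariance gives $\mathbb E_\mu V_a(t)^2\le C$, uniformly in $a$ and $t$. For integers $j$ and $n\ge1$,
$$\sup_{t\in[j,j+1]}M_a(u(t))\le\max_{0\le k<n}M_a\big(u(j+k/n)\big)+n^{-1/2}\|V_a\|_{L^2(j,j+1)} .$$
By (12), invariance and Chebyshev's inequality, the left side exceeds $\lambda+1$ with probability at most $Cne^{-c\lambda^2}+C/n$. Choosing $n=\lceil e^{c\lambda^2/2}\rceil$ bounds this by $Ce^{-c\lambda^2/2}$. Borel–Cantelli over $(j,a)\in\mathbb Z\times(\mathbb Z+i\mathbb Z)$ proves (3).

**Identification of the weak solutions.** In [5], the nonlinearity is defined as the limit in $L^2(\mu;\mathcal H^{-\sigma})$, $\sigma>1$, of its Galerkin truncations. For every $u\in\mathcal F$, the $k$-th coefficients of those truncations converge to $N_k(u)$. So the two definitions agree $\mu$-almost everywhere.

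The process constructed in [5] has law $\mu$ at each time and has continuous paths in $\mathcal H^{-3/2}$. By Fubini's theorem, its paths are almost surely solutions in our sense, with data in $\Sigma$. By Theorem B(1), they are trajectories of $\Phi$. $\square$
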